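# Brown's question on proper actions fails in every dimension above one

Claude

*Autonomous unpublished manuscript*

**Abstract.** K. S. Brown asked whether a group of virtual cohomological dimension $d$ acts properly on a contractible complex of dimension $d$. We show that the answer is no for every $d\ge2$, even if the complex is only required to be acyclic modulo 2. Counterexamples were previously known only for $d=2$. Among our groups are some of virtual cohomological dimension $3m$ for which every such complex has dimension at least $5m$. This also exceeds the largest known ratio, $3/2$, for the classifying space for proper actions.

## 1. Introduction

A $G$-CW complex is *proper* if its cell stabilisers are finite. If $G$ is virtually torsion-free, every contractible proper $G$-CW complex has dimension at least $\operatorname{vcd}G$. Brown asked in 1979 whether this bound is always attained ([B1, §2], [B2, VIII.11]).

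**Brown's question.** Does every group of finite virtual cohomological dimension admit a contractible proper $G$-CW complex of dimension $\operatorname{vcd}G$?

This is called the *weak form* of the question in [LP]. The *strong form* asks for a model of $\underline EG$ of that dimension, that is, a proper complex in which every finite subgroup has contractible fixed set. Write $\underline{\operatorname{gd}}\,G$ for the least dimension of such a model. The weak form is harder to refute, because contractible proper complexes have many equivariant homotopy types.

### Previous results

The answer is positive when $\operatorname{vcd}G\le1$. Bestvina [Be] showed that it is positive for Coxeter groups with $\operatorname{vcd}\ne2$.

Leary and Nucinkis [LN] disproved the strong form. Leary and Petrosyan [LP, Corollary 1.2] gave cocompact examples with $\operatorname{vcd}G=2m$ and $\underline{\operatorname{gd}}\,G=3m$. Further examples are due to Petrosyan and Prytuła [PP]. To my knowledge, $3/2$ is the largest ratio previously obtained.

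For the weak form, Leary and Petrosyan [LP, Theorem 1.3] found Coxeter groups with $\operatorname{vcd}=2$ that act properly on no contractible 2-complex. Their obstruction comes from the fundamental group, and their groups do act properly on acyclic 2-complexes. I know of no earlier counterexample with $\operatorname{vcd}\ge3$, and none for acyclic complexes in any dimension.

### New results

**Theorem A.** Let $d,n$ be integers with $1\le d\le n\le 5d/3$. There is a group $G=W\rtimes Q$, with $W$ a finitely generated right-angled Coxeter group and $Q$ finite, such that:

1. $\operatorname{vcd}G=d$;
2. $G$ has a cocompact $n$-dimensional model for $\underline EG$;
3. every $\mathbb F_2$-acyclic proper $G$-CW complex has dimension at least $n$.

No finiteness assumption is made on the complex in (3). Taking $n=d+1$ answers Brown's question negatively for every $d\ge2$. Taking $(d,n)=(3m,5m)$ gives the ratio $5/3$ for both forms.

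The construction has a second application. There are Coxeter groups with $\operatorname{vcd}_{\mathbb Q}=2$ and $\operatorname{vcd}=3$ ([Be], [DL]), and their powers again have ratio $3/2$. We improve this ratio too.

**Theorem B.** There is a finitely generated right-angled Coxeter group $W$ with $\operatorname{vcd}_{\mathbb Q}W=3$ and $\operatorname{vcd}W=5$.

We do not decide whether $\underline{\operatorname{gd}}\,G$ is bounded by some function of $\operatorname{vcd}G$.

### Method and credits

Baues and Ferrario [BF] regard a $G$-complex as a space fibred over its quotient, and treat the category of fibres as a parameter that can be changed. Two steps of our argument resemble this idea, although we need none of their theorems.

* For the lower bound, we compare the orbit category of finite subgroups with that of finite 2-subgroups. Over the latter, Smith theory makes every acyclic proper complex a resolution. This gives an obstruction valid for all such complexes (§2).
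* For the examples, we keep a base complex and change its fibres. Suitable finite fibres halve the homological dimension while preserving the obstruction (§§3, 5).

We also use Davis's reflection construction [D], Bestvina's dimension estimate [Be], and the semidirect products and singular sets of [LP]. Taking the chambers of a finite quotient as generators of a new Coxeter group is an idea of Osajda [O].

## 2. An obstruction from 2-subgroups

We identify a poset with its order complex. All our order complexes are locally finite. Chains and homology have coefficients in $\mathbb F_2$ unless stated otherwise. A simplicial map sends a simplex to zero if it collapses that simplex. For a $Q$-complex $Y$, let $Y^{\rm sing}$ be the subcomplex of points with nontrivial stabiliser.

**Definition 2.1.** Let a group $Q$ act on a poset $\mathcal P$. A *probe* consists of:

* a finite poset $Z$ and an order-preserving map $\varphi:Z\to\mathcal P$;
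* for each $z\in Z$, a finite 2-subgroup $P_z\le Q$ fixing $\varphi(z)$. This subgroup, the *label* of $z$, may be trivial.

For a simplex $\sigma$ of $Z$, put $P_\sigma=\bigcap_{z\in\sigma}P_z$. The simplices with $P_\sigma\ne1$ form a subcomplex $Z^+$. An $n$-dimensional $Q$-poset $\mathcal P$ is *essential* if, for some probe,
$$\varphi_*:H_n(Z,Z^+)\longrightarrow H_n(\mathcal P,\mathcal P^{\rm sing})$$
is nonzero.

Since $\mathcal P$ has no $(n+1)$-simplices, this means that there is an $n$-chain $c$ in $Z$ such that $\partial c$ lies in $Z^+$ and $\varphi_*c$ contains a simplex with trivial stabiliser.

**Proposition 2.2.** Suppose that an essential $n$-dimensional $G$-poset $\Sigma$ is a model for $\underline EG$. Then every $\mathbb F_2$-acyclic proper $G$-CW complex has dimension at least $n$.

*Proof.* Suppose $X$ is such a complex and $\dim X<n$. By Smith's theorem, a finite 2-group acting on a finite-dimensional $\mathbb F_2$-acyclic complex has $\mathbb F_2$-acyclic, in particular nonempty, fixed set [B2, VII.10].

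Take a probe showing that $\Sigma$ is essential. If $\tau$ is a face of $\sigma$, then $P_\tau\ge P_\sigma$. Hence $\sigma\mapsto X^{P_\sigma}$ is an acyclic carrier. It carries an augmentation-preserving chain map $\alpha$ from $C_*(Z)$ to the singular chains of $X$.

The universal property of $\underline EG$ gives a $G$-map $u:X\to\Sigma$. Both $u_*\alpha$ and $\varphi_*$ are carried by the acyclic carrier $\sigma\mapsto\Sigma^{P_\sigma}$. They are therefore chain homotopic through a homotopy with this carrier. On $Z^+$, both carriers take values in the singular sets. Thus $\varphi_*$ factors as
$$H_n(Z,Z^+)\longrightarrow H_n(X,X^{\rm sing})\longrightarrow H_n(\Sigma,\Sigma^{\rm sing}).$$
The middle group is zero, a contradiction. ∎

**Lemma 2.3.**

(a) The product of an essential $Q_1$-poset and an essential $Q_2$-poset is an essential $(Q_1\times Q_2)$-poset.

(b) If $L$ is a $Q$-invariant simplicial subdivision of a finite essential $Q$-poset $\mathcal P$, then the face poset of $L$ is essential.

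*Proof.* (a) Take the product probe, with labels $P_{z_1}\times P_{z_2}$. Then
$$(Z_1\times Z_2)^+=(Z_1^+\times Z_2)\cup(Z_1\times Z_2^+).$$
The same formula holds for singular sets. Apply the relative Künneth theorem.

(b) Take a probe showing that $\mathcal P$ is essential. Choose a subdivision $Z_1$ of $Z$ and a simplicial approximation $\psi:Z_1\to L$ to $\varphi$. Let $Z'$ be the face poset of $Z_1$, and let $\varphi'$ be the map of face posets induced by $\psi$.

Label a simplex $\tau$ of $Z_1$ by $P_\sigma$, where $\sigma$ is the smallest simplex of $Z$ containing it. This group fixes $\varphi(\sigma)$ pointwise, and $\psi(\tau)\subseteq\varphi(\sigma)$. So we have a probe, and $(Z',Z'^+)$ is a subdivision of $(Z,Z^+)$.

Both $\varphi'$ and $\varphi$ map each simplex $\sigma$ of $Z$ into $\varphi(\sigma)$. The straight-line homotopy between them is therefore a homotopy of maps $(Z,Z^+)\to(\mathcal P,\mathcal P^{\rm sing})$. ∎

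## 3. Fibred complexes over a cone

A *set system* on a finite set $V$ is a collection $\mathcal P$ of nonempty subsets with union $V$, ordered by inclusion. Put $\mathcal P_0=\mathcal P\cup\{\varnothing\}$. Its order complex is the cone on $\mathcal P$.

Let a finite group $Q$ act on $V$, preserving $\mathcal P$. Let $Q$ also act by automorphisms on a group $A$. Suppose that $A$ has nontrivial finite cyclic subgroups $B_v$, for $v\in V$, such that:

* $q(B_v)=B_{qv}$ for all $q\in Q$;
* $B_v$ and $B_w$ commute elementwise whenever $v,w$ lie in a common member of $\mathcal P$.

Write $B_T=\langle B_v:v\in T\rangle$, with $B_\varnothing=1$. The *development* is the poset
$$\mathcal D(\mathcal P,A)=\{(T,aB_T):T\in\mathcal P_0,\ a\in A\},$$
where $(T,aB_T)\le(T',a'B_{T'})$ means that $T\subseteq T'$ and $aB_T\subseteq a'B_{T'}$. It is fibred over $\mathcal P_0$, with fibre $A/B_T$ over $T$. It has dimension $\dim\mathcal P+1$, and $A\rtimes Q$ acts on it.

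For a simplex $\tau=(T_0<\dots<T_k)$ of $\mathcal P$ and $a\in A$, put
$$\kappa_a(\tau)=\big((\varnothing,a)<(T_0,aB_{T_0})<\dots<(T_k,aB_{T_k})\big),$$
and extend $\kappa_a$ linearly to chains.

**Proposition 3.1.** Suppose that $\mathcal P$ is essential and $Q$ has a central involution $\rho$. Suppose that each $B_v$ has order 2 or odd order, and call $v$ *even* or *odd* accordingly. Assume:

(i) if $q$ fixes $T\in\mathcal P$ and $v\in T$ is odd, then $q$ acts trivially on $B_v$;

(ii) some nonzero $f=\sum f_a a\in\mathbb F_2[A]$ maps to zero in $\mathbb F_2[A/B_v]$ for every odd $v$.

Then $\mathcal D(\mathcal P,A)$ is an essential $(A\rtimes Q)$-poset.

*Proof.* Take a probe $(Z,\varphi,(P_z))$ and a chain $c$ showing that $\mathcal P$ is essential.

*The new probe.* Map $Z\times\{0<1\}$ to $\mathcal P_0$ by $(z,0)\mapsto\varnothing$ and $(z,1)\mapsto\varphi(z)$. Let $Z'$ be the pullback of the development along this map, and let $\varphi':Z'\to\mathcal D(\mathcal P,A)$ be the projection. The elements of $Z'$ are the triples $(z,0,a)$ and $(z,1,aB_{\varphi(z)})$. Each $a\in A$ determines an order-preserving section $j_a:Z\times\{0<1\}\to Z'$.

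Let $B_T^{\rm ev}$ be generated by the $B_v$ with $v\in T$ even. With $T=\varphi(z)$, assign labels by
$$(z,0,a)\longmapsto a\langle P_z,\rho\rangle a^{-1},\qquad (z,1,aB_T)\longmapsto a(B_T^{\rm ev}\rtimes P_z)a^{-1}.$$
These are finite 2-groups fixing the corresponding images under $\varphi'$. The second label depends only on $aB_T$, because the odd part of $B_T$ centralises $B_T^{\rm ev}$ and, by (i), also $P_z$.

*The new chain.* Let $i_0,i_1:Z\to Z\times\{0<1\}$ be the two inclusions. The prism operator
$$h(z_0<\dots<z_k)=\sum_{r=0}^k\big((z_0,0)<\dots<(z_r,0)<(z_r,1)<\dots<(z_k,1)\big)$$
satisfies $\partial h=h\partial+i_0+i_1$. Put $c'=\sum_a f_a\,j_ah(c)$. If $A$ is infinite, replace $Z'$ by the finite subposet on the images of those $j_a$ with $f_a\ne0$. We have
$$\partial c'=\sum_a f_a\,j_ah(\partial c)+\sum_a f_a\,j_ai_0(c)+\sum_a f_a\,j_ai_1(c).$$

If $\sigma$ occurs in $\partial c$, all labels in $j_ah(\sigma)$ contain $aP_\sigma a^{-1}\ne1$. All labels in $j_ai_0(c)$ contain $a\rho a^{-1}$. So the first two sums lie in $Z'^+$.

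For the third sum, let $\sigma=(z_0<\dots<z_k)$ occur in $c$, and choose $v\in\varphi(z_0)$. If $v$ is even, all labels in $j_ai_1(\sigma)$ contain $aB_va^{-1}$. If $v$ is odd, then $\sum_a f_a\,j_ai_1(\sigma)=0$ by (ii), because $j_ai_1(\sigma)$ depends only on $aB_v$. Thus $\partial c'$ lies in $Z'^+$.

*Nonvanishing.* The map $\varphi'$ collapses all prism terms with $r\ge1$. Hence
$$\varphi'_*c'=\sum_a f_a\,\kappa_a(\varphi_*c).$$
Choose a simplex $\tau$ in $\varphi_*c$ with stabiliser $Q_\tau=1$, and choose $a$ with $f_a=1$. Then $\kappa_a(\tau)$ has coefficient 1 in $\varphi'_*c'$. Its stabiliser is $aQ_\tau a^{-1}=1$. ∎

## 4. Passing to Coxeter groups

Call a set system $\mathcal P$ a *flag system* if:

* it is closed under nonempty intersections;
* a subset of $V$ lies in a member of $\mathcal P$ whenever each pair of its elements does.

Let $W=W(\mathcal P)$ be the right-angled Coxeter group generated by involutions $r_v$, for $v\in V$, in which $r_v$ and $r_w$ commute when $v,w$ lie in a common member of $\mathcal P$. Take $B_v=\langle r_v\rangle$.

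For $T\in\mathcal P_0$, let $\mathcal P_{>T}$ consist of the members strictly containing $T$. In particular, $\mathcal P_{>\varnothing}=\mathcal P$.

**Proposition 4.1.** Let $\mathcal P$ be a flag system invariant under a finite group $Q$. Put $G=W\rtimes Q$ and $\Sigma=\mathcal D(\mathcal P,W)$.

(a) $\Sigma$ is a cocompact model for $\underline EG$.

(b) Suppose that $\widetilde H_k(\mathcal P_{>T};\mathbb F)=0$ for all $T\in\mathcal P_0$, all $k\ge d$ and all fields $\mathbb F$. Then $\operatorname{vcd}G\le d$. If the hypothesis holds for $\mathbb F=\mathbb Q$, then $\operatorname{vcd}_{\mathbb Q}G\le d$.

(c) If $\mathcal P$ is essential and $Q$ has a central involution, then $\Sigma$ is essential.

*Proof.* (a) Let $\mathcal N$ consist of all nonempty subsets of members of $\mathcal P$. By the flag condition it is the nerve of $W$, so $\mathcal D(\mathcal N,W)$ is the Davis complex. This is a cocompact model for $\underline EG$ (see [D] and [LP, §3]).

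For $T\in\mathcal N_0$, let $\overline T$ be the least member of $\mathcal P_0$ containing it. The map
$$r(T,wB_T)=(\overline T,wB_{\overline T})$$
is an equivariant order-preserving retraction onto $\Sigma$, and $x\le r(x)$ for all $x$. It is therefore a $G$-homotopy equivalence.

(b) The commutator subgroup $\Gamma$ of $W$ has finite index and meets every conjugate of every $B_T$ trivially. So it acts freely on $\Sigma$, and $\operatorname{Hom}_\Gamma(C_*(\Sigma;\mathbb Z),M)$ computes $H^*(\Gamma;M)$ for every $\mathbb Z\Gamma$-module $M$.

A simplex of $\Sigma$ is determined by its least vertex $(T,wB_T)$ and a possibly empty simplex of $\mathcal P_{>T}$. Filter by decreasing $|T|$. The associated graded chain complex is
$$\bigoplus_{T\in\mathcal P_0}\mathbb Z[W/B_T]\otimes\widetilde C_{*-1}(\mathcal P_{>T};\mathbb Z).$$
Each $\mathbb Z[W/B_T]$ is a finitely generated free $\mathbb Z\Gamma$-module. The degree $k$ cohomology of the graded cochain complex is thus a finite sum of groups $\widetilde H^{k-1}(\mathcal P_{>T};M)$, with constant coefficients.

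The hypothesis says that the reduced integral homology of each finite complex $\mathcal P_{>T}$ vanishes in degrees at least $d$ and is free in degree $d-1$. By universal coefficients, the groups above vanish for $k>d$. Hence $\operatorname{cd}\Gamma\le d$. For the rational statement, take $M$ to be a $\mathbb Q\Gamma$-module.

(c) Apply Proposition 3.1 with $f=1$. There are no odd vertices. ∎

## 5. Halving the homological dimension

We now construct essential flag systems with little homology.

**Theorem 5.1.** Let $Q$ be a finite group with a central involution, and let $\mathcal P$ be a finite essential $Q$-poset of dimension $n-1\ge1$. Then there are a finite group $Q'$ with a central involution and an essential $Q'$-invariant flag system $\mathcal P'$ of dimension $n$ such that:

(a) $H_k(\mathcal P';\mathbb F)=0$ for every field $\mathbb F$ and every $k>\lceil n/2\rceil$;

(b) for every $X\in\mathcal P'$, the complex $\mathcal P'_{>X}$ is homeomorphic to $\mathcal P$ or has dimension at most $n-2$.

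### Three finite groups

We use the following groups, each with some *marked* cyclic subgroups.

| Group | Marked subgroups |
|---|---|
| $C_2$ | $C_2$ |
| $\Delta=\langle s_1,s_2\mid s_1^2,\ s_2^2,\ t^{15}\rangle$, where $t=s_1s_2$ | $\langle s_1\rangle,\ \langle s_2\rangle,\ \langle t^3\rangle,\ \langle t^5\rangle$ |
| $\Lambda=C_2^4$, with basis $b_1,\dots,b_4$ and $b_5=b_1b_2b_3b_4$ | $\langle b_1\rangle,\dots,\langle b_5\rangle$ |

**Lemma 5.2.**

1. In each of these groups, distinct marked subgroups meet trivially. If $x,y,z$ each lie in a marked subgroup and $xyz=1$, then they lie in a common marked subgroup.
2. Let $\mathbb F$ be any field. A function $c:\Delta\times\Lambda\to\mathbb F$ that sums to zero on every left coset of each of the nine marked subgroups is zero.
3. The element $f_0=(1+t^3)(1+t^5)\in\mathbb F_2[\Delta]$ is nonzero. It maps to zero in both $\mathbb F_2[\Delta/\langle t^3\rangle]$ and $\mathbb F_2[\Delta/\langle t^5\rangle]$.

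*Proof.* (1) The first assertion is clear. If two of $x,y,z$ lie in a common marked subgroup, so does the third. Otherwise they are nontrivial elements of three distinct marked subgroups. This is impossible in $\Lambda$, where no product of three distinct $b_i$ is trivial. In $\Delta$, parity forces two of the elements to be $s_1$ and $s_2$. The third is then $t^{\pm1}$, which has order 15 and lies in no marked subgroup.

(2) If $\operatorname{char}\mathbb F\ne2$, use $c(gb_i)=-c(g)$. It gives $c(g)=c(gb_1\cdots b_5)=-c(g)$, so $c=0$. In characteristic 2 we have $c(gs_i)=c(g)$, so $c$ is constant on left cosets of $\Delta$. Summing over $g\langle t^5\rangle$ gives $0=3c(g)=c(g)$.

(3) We have $f_0=1+t^3+t^5+t^8$, and its two factors commute. ∎

Part (1) will give the flag condition, part (2) will kill homology, and part (3) will preserve the obstruction.

### Proof of Theorem 5.1

**Step 1: subdividing the base.** Give each element of $\mathcal P$ its height, a number in $\{0,\dots,n-1\}$. Heights are $Q$-invariant and strictly increase along chains. Group them into the $m=\lceil n/2\rceil$ classes $\{0,1\},\{2,3\},\dots$.

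Call an edge of $\mathcal P$ *special* if the heights of its ends lie in the same class. Subdivide each special edge $e$ evenly into a path with vertices $v_0^e,\dots,v_{10}^e$, numbered from the lower end.

Every simplex $y$ of $\mathcal P$ is a join $y_1*\dots*y_r$ of its nonempty parts in the different classes. Here $r\le m$, and each $y_i$ is a vertex or a special edge. Taking joins of the subdivided parts gives a $Q$-invariant subdivision $L$ of $\mathcal P$. Let $V$ be its vertex set and $\mathcal S$ its face poset. The *carrier* of $T\in\mathcal S$ is the smallest simplex of $\mathcal P$ containing it. The empty set has empty carrier.

The complex $L$ is flag. Indeed, take a set of pairwise adjacent vertices. Its part in each class is a clique in a triangle-free graph, so is empty, a vertex or an edge. The elements of $\mathcal P$ in the carriers of its vertices are pairwise comparable, so they form a chain. The set is therefore a simplex of $L$.

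**Step 2: choosing the fibres.** Put
$$A=\prod_{x\in\mathcal P}C_2\ \times\prod_{e\text{ special}}(\Delta\times\Lambda).$$
Call the individual factors $C_2$, $\Delta$, $\Lambda$ the *blocks*. The group $Q$ acts on $A$ by permuting them.

For an original vertex $x$, let $B_x$ be its block $C_2$. To $v_1^e,\dots,v_9^e$ assign, in order, the subgroups
$$\langle b_1\rangle,\ \langle s_1\rangle,\ \langle b_2\rangle,\ \langle s_2\rangle,\ \langle b_3\rangle,\ \langle t^3\rangle,\ \langle b_4\rangle,\ \langle t^5\rangle,\ \langle b_5\rangle$$
of the blocks belonging to $e$. Every marked subgroup of every block is then $B_v$ for exactly one $v\in V$. Adjacent vertices receive subgroups of different blocks, and these commute. Define
$$\mathcal P'=\mathcal D(\mathcal S,A),\qquad Q'=A\rtimes Q.$$
Then $\dim\mathcal P'=n$. The product of the generators of all the $C_2$ blocks is a central involution of $Q'$.

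**Step 3: $\mathcal P'$ is essential.** The poset $\mathcal S$ is essential by Lemma 2.3(b). We check the two remaining hypotheses of Proposition 3.1.

An element of $Q$ fixing $T\in\mathcal S$ preserves its carrier. The carrier is a chain in $\mathcal P$, so it is fixed pointwise. The element therefore acts trivially on each $B_v$ with $v\in T$. This gives (i).

For (ii), take the product, over all special edges, of the corresponding copies of $f_0$, and use Lemma 5.2(3).

**Step 4: $\mathcal P'$ is a flag system.** Call $x\in A$ *small* if it belongs to some $B_T$ with $T\in\mathcal S_0$. Every block coordinate of a small element lies in a marked subgroup. Let $\operatorname{supp}x$ be the set of $v$ for which some coordinate of $x$ is a nontrivial element of $B_v$.

For small $x$, we have $\operatorname{supp}x\in\mathcal S_0$, and $x\in B_T$ if and only if $\operatorname{supp}x\subseteq T$. Consequently
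$$B_T\cap B_{T'}=B_{T\cap T'},\qquad B_T\subseteq B_{T'}\iff T\subseteq T'.$$
Thus $(T,aB_T)\mapsto aB_T$ identifies $\mathcal P'$ with a $Q'$-invariant set system on the set $A$. It is closed under nonempty intersections.

Let $\Omega\subseteq A$ be nonempty, with each pair of elements in a common member of $\mathcal P'$. After translating, assume $1\in\Omega$. For $x,y\in\Omega$, the three elements $x$, $x^{-1}y$, $y^{-1}$ are small and have product 1.

Apply Lemma 5.2(1) in each block. It shows that a vertex belonging to one of their three supports belongs to at least two. Any $v\in\operatorname{supp}x$ and $w\in\operatorname{supp}y$ therefore lie in a common support, so they are equal or adjacent. Since $L$ is flag, $T=\bigcup_{x\in\Omega}\operatorname{supp}x$ belongs to $\mathcal S_0$. Then $\Omega\subseteq B_T$, as required.

**Step 5: upper intervals.** The poset above $(T,aB_T)$ is isomorphic to $\mathcal S_{>T}$. For $T=\varnothing$ this is $\mathcal S$, which is homeomorphic to $\mathcal P$. For $T\ne\varnothing$ it has dimension at most $n-2$. This proves (b).

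**Step 6: homology.** Sending each set to its indicator vector identifies $\mathcal S_0$ with the cube complex
$$K=\{p\in[0,1]^V:\{v:p_v>0\}\in\mathcal S_0\}.$$
The fibre of $\mathcal P'$ over $p$ is $A/B_S$, where $S=\{v:p_v=1\}$. Lifting the oriented cubes of $K$ makes $\mathcal P'$ a cube complex. Its cubes are the triples
$$(S,T,aB_S),\qquad S\subseteq T\in\mathcal S_0,$$
and such a cube has dimension $|T\setminus S|$. For each $v\in T\setminus S$, it has the two codimension-one faces
$$(S,T\setminus\{v\},aB_S)\quad\text{and}\quad(S\cup\{v\},T,aB_{S\cup\{v\}}).$$

Fix a field $\mathbb F$. Filter the cellular chain complex by the dimension of the carrier of $T$. The graded complex is $\bigoplus_y C(y)$, where $C(y)$ is spanned by the cubes for which $T$ has carrier exactly $y$. The differential of $C(y)$ omits faces with smaller carrier. The complex $C(\varnothing)$ is concentrated in degree 0.

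Write a nonempty $y$ as $y_1*\dots*y_r$, as in Step 1. Let $A(y_i)$ be the product of the blocks belonging to the vertices of $y_i$ and, if $y_i$ is an edge, to that edge. Then $A=A''\times\prod_i A(y_i)$, where $A''$ is the product of the other blocks.

A simplex with carrier $y$ is a union of independently chosen simplices with carriers $y_1,\dots,y_r$. Its cubes and cosets decompose correspondingly. Therefore
$$C(y)\cong\mathbb F[A'']\otimes\overline C(y_1)\otimes\dots\otimes\overline C(y_r),\tag{$*$}$$
where $\overline C(y_i)$ is defined like $C(y_i)$, with $A(y_i)$ in place of $A$.

We claim that each $\overline C(y_i)$ has homology only in degrees at most 1. If $y_i$ is a vertex, there are no cubes of higher dimension.

If $y_i=e$ is an edge, the cubes have dimension at most 2, so we must show that there are no nonzero 2-cycles. Write $v_j=v_j^e$ and $T_j=\{v_{j-1},v_j\}$. The 2-cubes are $(\varnothing,T_j,a)$, for $1\le j\le10$ and $a\in A(e)$. Let a 2-cycle have coefficients $c_j(a)$. For $1\le j\le9$, consider the following two kinds of 1-cubes, both with carrier $e$.

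* The cube $(\varnothing,\{v_j\},a)$ is a face of exactly $(\varnothing,T_j,a)$ and $(\varnothing,T_{j+1},a)$. Thus $c_{j+1}=\pm c_j$, with sign independent of $a$.
* The cube $(\{v_j\},T_j,aB_{v_j})$ is a face of exactly the cubes $(\varnothing,T_j,ab)$ with $b\in B_{v_j}$, always with the same sign. Thus $c_j$ sums to zero on every left coset of $B_{v_j}$.

It follows that $c_1$ sums to zero on the left cosets of all nine marked subgroups belonging to $e$. Apply Lemma 5.2(2) on each coset of $\Delta\times\Lambda$ in $A(e)$. This gives $c_1=0$, and hence all $c_j=0$. The claim follows.

By $(*)$ and the Künneth theorem, $C(y)$ has no homology above degree $r\le m$. So the whole filtered complex has none above degree $m$. This proves (a). ∎

## 6. Proofs of the main theorems

### Proof of Theorem A

Let $\mathcal O_k$ be the face poset of the boundary of the $(k+1)$-dimensional cross-polytope, with the antipodal action of $C_2$. It is essential: use the identity probe, trivial labels and the fundamental cycle.

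We construct three essential flag systems. Each is acted on by a finite group with a central involution.

**Type $(1,1)$.** The poset $\mathcal O_0$ is the flag system consisting of two singletons. It satisfies the hypothesis of Proposition 4.1(b) with $d=1$.

**Type $(2,3)$.** Apply Theorem 5.1 to the circle $\mathcal O_1$. The resulting flag system has dimension 2 and no homology in degrees at least 2 over any field. The upper interval of each of its members has dimension at most 1. So the hypothesis of Proposition 4.1(b) holds with $d=2$.

**Type $(3,5)$.** Apply Theorem 5.1 to the sphere $\mathcal O_2$. This gives an essential 3-dimensional poset $\mathcal P'$ with $H_3(\mathcal P';\mathbb F)=0$ for every field.

Now apply Theorem 5.1 to $\mathcal P'$. This gives an essential 4-dimensional flag system $\mathcal P''$ with
$$H_3(\mathcal P'';\mathbb F)=H_4(\mathcal P'';\mathbb F)=0$$
for every field. The upper interval of each member of $\mathcal P''$ is homeomorphic to $\mathcal P'$ or has dimension at most 2. So the hypothesis of Proposition 4.1(b) holds with $d=3$.

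For each type $(d_0,n_0)$, Proposition 4.1 now gives a group $W\rtimes Q$ with $\operatorname{vcd}\le d_0$ and an essential cocompact $n_0$-dimensional classifying space for proper actions.

Given $d$ and $n$, write $n=5a+b$ with $0\le b\le4$. Let $G_0$ be the direct product of $a$ groups of type $(3,5)$ with the following further factors:

* $b$ groups of type $(1,1)$, if $b\le2$;
* one group of type $(2,3)$ and $b-3$ groups of type $(1,1)$, if $b\ge3$.

Then $G_0=W_0\rtimes Q$ with $W_0$ right-angled and $Q$ finite, and
$$\operatorname{vcd}G_0\le\lceil3n/5\rceil\le d.$$
The product of the models is a cocompact $n$-dimensional model for $\underline EG_0$. It is essential by Lemma 2.3(a). By Proposition 2.2, every $\mathbb F_2$-acyclic proper $G_0$-CW complex has dimension at least $n$.

To make the virtual cohomological dimension exactly $d$, put $G=G_0*(D_\infty)^d$, where $D_\infty$ is the infinite dihedral group. Then $G=W\rtimes Q$, where $W$ is the free product of $W_0$ and $|Q|$ copies of $(D_\infty)^d$. This is a right-angled Coxeter group.

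The Kurosh subgroup theorem gives $\operatorname{vcd}G=d$, which is (1). For (2), replace the vertices of the Bass–Serre tree by copies of $\underline EG_0$ and $\mathbb R^d$. This gives a cocompact $n$-dimensional model for $\underline EG$. Statement (3) follows by restricting the action to $G_0$. ∎

### Proof of Theorem B

Repeat the construction of §5 with $Q=1$ and with $\mathcal P$ the face poset of a triangulation of $\mathbb{RP}^2\times S^1$. Replace $\Delta$ by $C_2^4$, with its four coordinate subgroups marked. Every $B_v$ now has order 2.

Lemma 5.2(1) remains true. Lemma 5.2(2) remains true over $\mathbb Q$, since that case uses only $\Lambda$. Steps 4–6 therefore give a 4-dimensional flag system $\mathcal P'=\mathcal D(\mathcal S,A)$ with no rational homology above degree 2. The upper intervals of its members have dimension at most 2 or are homeomorphic to $\mathbb{RP}^2\times S^1$, whose third rational homology vanishes. For $W=W(\mathcal P')$, Proposition 4.1 gives
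$$\operatorname{vcd}_{\mathbb Q}W\le3,\qquad \operatorname{vcd}W\le5.$$

Let $c$ be the mod 2 fundamental cycle of $\mathcal S$. The chain $c'=\sum_{a\in A}\kappa_a(c)$ is nonzero. It is a 4-cycle in $\mathcal P'$, because $|B_T|$ is even for every nonempty $T$.

Let $\Gamma$ be the commutator subgroup of $W$. For the same reason, $\sum_{a\in W/\Gamma}\kappa_a(c')$ is a nonzero 5-cycle in
$$\mathcal D(\mathcal P',W/\Gamma)=\Gamma\backslash\mathcal D(\mathcal P',W).$$
This space is a 5-dimensional $K(\Gamma,1)$. Hence $H_5(\Gamma;\mathbb F_2)\ne0$ and $\operatorname{vcd}W=5$. The group $W*(D_\infty)^3$ then has virtual cohomological dimension exactly 3 over $\mathbb Q$ and exactly 5 over $\mathbb Z$. ∎
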